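# Finite-time blow-up from smooth data for the active vector equations between Euler and electron MHD

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chae and Jeong introduced the system $\partial_tB+V\cdot\nabla B=B\cdot\nabla V$, $V=-\operatorname{curl}(-\Delta)^{-a/2}B$, which interpolates between the 3D Euler equations ($a=2$) and electron MHD ($a=0$). They proved local well-posedness for $1\le a\le2$ and asked whether singularities form. For every $1<a<2$ we construct smooth, compactly supported data on $\mathbb R^3$ whose solution blows up in finite time, with no external force. The field $B$ stays in $C^\alpha$ up to the singular time for every $\alpha$ below the scale-critical exponent $2-a$.

## 1. Introduction

Let $\Lambda=(-\Delta)^{1/2}$. We study, on $\mathbb R^3$,

$$\partial_tB+V\cdot\nabla B=B\cdot\nabla V,\qquad V=-\operatorname{curl}\Lambda^{-a}B,\qquad \operatorname{div}B=0. \tag{1.1}$$

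Chae and Jeong [1, Theorem A] proved that for $1\le a\le 2$ and $s>5/2$, every divergence-free $H^s$ datum has a unique local solution in $C_tH^s$. The solution continues as long as $\int\|(1+|k|)\widehat B\|_{L^1}\,dt$ is finite. Hence an $H^\infty$ datum gives a *smooth* solution, meaning one in $C_tH^m$ for all $m$, as long as the $H^3$ norm stays bounded. This is the only result about (1.1) that we use. The problem of singularity formation for the interpolating models is posed in [1, §4].

**Theorem.** *Let $1<a<2$. Let $B_*\in C_c^\infty(\mathbb R^3)$ be even and divergence-free with $B_*(0)\neq0$, and let $0\le\alpha_0<2-a$ and $\eta_0>0$. There are $T\in(0,\eta_0)$ and a divergence-free $B_0\in C_c^\infty(\mathbb R^3)$ with $\|B_0-B_*\|_{C^{\alpha_0}}<\eta_0$, whose solution of (1.1) is smooth on $[0,T)$ and satisfies*

$$\int_0^T|\nabla V(t,0)|\,dt=\infty,\qquad \limsup_{t\uparrow T}\,(T-t)|\nabla V(t,0)|=\infty .$$

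*Moreover, $B\in C([0,T];C^\alpha)$ for every $0\le\alpha<2-a$, while $\int_0^T\|B\|_{C^\alpha}\,dt=\infty$ for every $\alpha>2-a$. In particular, $T$ is the maximal time of existence in every $H^s$, $s>5/2$.*

Since $B$ stays bounded, the Beale–Kato–Majda criterion in terms of $\int\|B\|_{L^\infty}dt$ fails for every $1<a<2$. The endpoint $a=1$ is not covered by our proof.

### Previous results

For $a=2$, Elgindi [5] proved blow-up from $C^{1,\alpha}$ velocities. Córdoba and Martínez-Zoroa, partly with Zheng, developed the method of layer cascades [6, 7]. Unforced blow-up from $C_c^\infty$ data was obtained in 2026 by OpenAI [8]; see the exposition [9], and [10, 11] for the periodic and axisymmetric cases.

For $a=0$ there are axisymmetric singularities [3], but the Cauchy problem is ill-posed in Sobolev spaces [4].

System (1.1) contains the generalized SQG equations as $x_3$-independent solutions. For these, blow-up of classical finite-energy solutions is known with a boundary [13], and with a force of finite regularity when $0<a<1$ [12].

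For $1<a<2$, axisymmetric local theory and travelling waves were obtained in [2]. To our knowledge, no finite-energy blow-up for (1.1) was known for any $a$ in this range.

### The mechanism

The proof in [8] controls the linearized flow through a one-sided bound on the pressure Hessian. For $a<2$ the linearization contains a dispersive term of positive order $2-a$. We use this term to drive a different instability.

Suppose that near the origin $B$ points along $e$ and $\nabla V\approx S\,e\otimes n$ with $n\perp e$. This is a shear along the field lines. A wave $A\cos(k\cdot x)$ with $k$ almost parallel to $e\times n$ obeys

$$\dot A=(\nabla V)A+\Omega\,\tfrac{k}{|k|}\times A,\qquad \Omega=(B\cdot k)|k|^{1-a}.$$

Because $a<2$, a very small tilt of a large wave vector gives $\Omega=\omega S$ for any chosen $\omega\in(0,1)$. The growth rate is then $S\sqrt{\omega(1-\omega)}$. Three facts allow us to iterate.

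1. The best rate, $S/2$, also bounds the growth of every perturbation in the energy norm (Lemma 2.1). So errors cannot outgrow the wave.
2. The waves $\omega$ and $1-\omega$ have the same growth rate but different polarizations. Their difference generates a new shear, again along $e$. Superpositions of such pairs approximate any time profile.
3. Spreading the wave over many octaves of $|k|$ makes this cancellation uniform in space.

The layer cascade is due to [6, 7], and the use of exact unforced solutions with summable initial increments follows [8]. We also use short-wave asymptotics [14, 15], high-order approximate solutions as in [16], and tangential vector fields as in [17].

## 2. Three estimates

Fix $1<a<2$ and put $\gamma=a-1$ and $\beta=2-a$. We write $\|\cdot\|$ for the $L^2$ norm and $\|b\|_E=\|\Lambda^{-a/2}b\|$. Matrices carry the operator norm, $(\nabla V)_{ij}=\partial_jV_i$, and $(e\otimes n)x=(n\cdot x)e$. Fix a radial cutoff $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Set

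$$P=-\operatorname{curl}\Lambda^{-a},\qquad P_{\le R}=\chi(D/R)P,\qquad P_{>R}=P-P_{\le R},\qquad Q(b,b')=\operatorname{curl}(Pb\times b').$$

Then (1.1) reads $\partial_tB=Q(B,B)$. The multiplier $P$ is symmetric and homogeneous of degree $-\gamma>-3/2$, so $\|PB\|_{W^{m,\infty}}\le C_m\|B\|_{H^{m+2}}$. By uniqueness, even data give even solutions. For these, $V$ is odd and the origin is fixed by the flow.

**Lemma 2.1 (sharp energy bound).** *Let $U$ and $B'$ be smooth with bounded derivatives of all orders $\ge0$, and let $\operatorname{div}U=0$. If $b\in H^\infty\cap E$ is divergence-free and $\partial_tb=\operatorname{curl}(U\times b+Pb\times B')+h$, then*

$$\frac d{dt}\|b\|_E\le\|\operatorname{Sym}\nabla U\|_\infty\|b\|_E+\|h\|_E .$$

*Proof.* The $E$ inner product of $b$ with $\operatorname{curl}F$ is $-\int Pb\cdot F$. So the term containing $B'$ contributes nothing.

For the other term, use $\Lambda^{-a}=c_a\int_0^\infty s^{-a/2}(s-\Delta)^{-1}ds$, where $c_a>0$. Put $u=(s-\Delta)^{-1}b$ and $v=\operatorname{curl}u$, so that $b=su+\operatorname{curl}v$. The identity $(\operatorname{curl}v)\times v=v\cdot\nabla v-\nabla|v|^2/2$, and the same identity for $u$, give

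$$\int v\cdot(U\times b)=\int U\cdot(v\cdot\nabla v-s\,u\cdot\nabla u)=\int\big(s\,u\cdot(\nabla U)u-v\cdot(\nabla U)v\big).$$

The modulus of this is at most $\|\operatorname{Sym}\nabla U\|_\infty(s\|u\|^2+\|v\|^2)$, and $s\|u\|^2+\|v\|^2=\langle (s-\Delta)^{-1}b,b\rangle$. Now integrate against $c_as^{-a/2}ds$. ∎

**Lemma 2.2.** *For $R\ge1$ and vector fields $X_1,\dots,X_j$, viewed as differential operators,*

$$\big\|[X_1,[\dots,[X_j,P_{>R}]\dots]]\big\|_{L^2\to L^2}\le C_jR^{-\gamma}\sum_{m_1+\dots+m_j=j}\ \prod_i\|\nabla^{m_i}X_i\|_\infty .$$

*In particular, if $\operatorname{div}B=0$, then*

$$|\langle u,B\cdot\nabla P_{>R}u\rangle|=\tfrac12|\langle u,[B\cdot\nabla,P_{>R}]u\rangle|\le CR^{-\gamma}\|\nabla B\|_\infty\|u\|^2. \tag{2.1}$$

*Proof.* The kernel $\mathcal K$ of $P_{>R}$ satisfies $|\nabla^m\mathcal K(y)|\le C_m|y|^{\gamma-3-m}\langle Ry\rangle^{-2}$. So every $\mathcal K'$ obtained from it by applying operators $y_i\partial_l$ has $L^1$ norm $O(R^{-\gamma})$.

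Commuting with $X$ applies $X(x)\cdot\nabla_x+X(x')\cdot\nabla_{x'}+\operatorname{div}X(x')$ to the kernel. Write $X(x)-X(x')$ as an average of $\nabla X$ applied to $x-x'$. By induction, the kernel of the iterated commutator is a finite sum of terms $c(x,x')\mathcal K'(x-x')$. Here $c$ is a product of averaged derivatives of the $X_i$, of total order $j$. Schur's test concludes the proof. ∎

**Lemma 2.3.** *Let $B$ be a smooth solution with $\|B\|_{H^4}\le H$, where $H\ge1$. Let $D_1,D_2,D_3$ be the derivatives along a fixed basis of $\mathbb R^3$. Let $q(t)$ be the supremum over $x$ of the norm of the matrix of $\nabla V$ in this basis. Then for $m\ge2$,*

$$\frac d{dt}\|D^mB\|\le(\|\nabla V\|_\infty+mq+1)\|D^mB\|+C_{m,D}H^{C(m+1)},\qquad C=C(a).$$

*Here $D^mB$ is the full tensor of derivatives of order $m$.*

*Proof.* Apply $D^m$ to (1.1) and pair with $D^mB$. The term $V\cdot\nabla D^mB$ drops out. The transport terms with exactly one derivative on $V$ contribute $mq$. The term $D^mB\cdot\nabla V$ contributes $\|\nabla V\|_\infty$.

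In $B\cdot\nabla PD^mB$, split $P$ at $R=(CH)^{1/\gamma}$. By (2.1) the high part contributes at most $1/2$ to the growth rate. The low part has norm at most $C_{m,D}R^{m+1}H^2$.

Each remaining term is a product of derivatives of $\nabla^2V$ and $\nabla B$ of total order $m-2$. By the Moser inequality and interpolation, their total norm is at most

$$C_{m,D}H\|B\|_{H^{m-\gamma}}\le\tfrac12\|D^mB\|+C_{m,D}H^{1+m/\gamma}.\qquad∎$$

## 3. Adding a wave packet to a solution

**Conventions.** We use a small parameter $0<\varepsilon\le\varepsilon_0(a)$ and a large parameter $K$. Put

$$\rho=e^{\sqrt\varepsilon K},\qquad\lambda=e^{\varepsilon^{1/4}K},\qquad\delta=\min(\beta^3,\gamma)/20 .$$

The letter $C$, without subscripts, denotes constants that depend **only on $a$**. Constants implied by $\lesssim$ and $O(\cdot)$, and exponents called $N$, may also depend on $\varepsilon$, on fixed data such as $B_*,f,\varphi$, and on the order of differentiation or iteration. They never depend on $K$, on $T$, or on the solution.

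Since $\rho=\lambda^{\varepsilon^{1/4}}$, any $\rho^C$ is less than a prescribed power of $\lambda$ once $\varepsilon_0$ is small. This imposes finitely many conditions on $\varepsilon_0$. The parameter $K$ is always chosen last.

Fix a nonnegative even mollifier supported in the unit ball, and let $J_s$ denote mollification at scale $s\le 1$. Fix numbers $\kappa_m\ge1$ such that

$$\|B_*\|_{H^m}\le\kappa_m,\qquad\|J_su\|_{H^m}\le\kappa_ms^{-m}\|u\|.$$

### 3.1 Statement

Let $B$ be an even smooth solution on $[-T,0]$, where $T\le1$. Put

$$M(t)=\nabla V(t,0),\qquad b_0=|B(0,0)|,\qquad g(t)=\exp\Big(-\int_t^0\|\operatorname{Sym}\nabla V\|_\infty\Big).$$

Given a unit vector $\xi_0\perp B(0,0)$ and a number $S>0$, consider

$$\dot\xi=-M^T\xi,\quad\xi(0)=\xi_0;\qquad \dot A_\omega=MA_\omega+S\omega|\xi|^{-\gamma}\,\hat\xi\times A_\omega,\quad A_\omega\perp\xi, \tag{3.1}$$

where $\hat\xi=\xi/|\xi|$. The constraint $A_\omega\perp\xi$ is preserved in time. Also $\xi(t)\perp B(t,0)$, because $\partial_tB(t,0)=MB(t,0)$.

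For fixed real $f\in C_c^\infty(0,1)$ and $\varphi\in C_c^\infty(1,\infty)$, and a number $S'>0$, define for $z\in\mathbb R^3$

$$G(t,z)=S'e^{-z_2^2}\iint|\xi|^\beta(\hat\xi\times A_\omega)\otimes\hat\xi\ \cos(rz_1+\omega r^\gamma z_3)\,f(\omega)\varphi(r)\,d\omega\,dr. \tag{3.2}$$

**Proposition 3.1.** *Assume the following, for all $m,j\ge0$ and $t\in[-T,0]$.*

* **(P1)** *$\int_{-T}^0\|\nabla V\|_\infty\le3K$, $\ \|B(t)\|_{H^m}\lesssim\rho^{C(m+1)}$ and $b_0\ge1/\rho$. The flow maps of $V$ between any two times have Lipschitz constants $\lesssim\rho^C$.*
* **(P2)** *$1\le S,S'\le\rho$, and $|\partial_\omega^jA_\omega(t)|\lesssim\rho^{C(j+1)}g(t)$ on $\operatorname{supp}f$.*
* **(P3)** *$\int_{-T}^0\sup_z|G(t,z)|\,dt\lesssim K$.*

*Then for large $K$ there are an even smooth solution $B^+=B+b$ on $[-T,0]$ and a map $z(t,x)$ with $z(t,0)=0$ such that*

$$|\nabla Pb(t,x)-G(t,z(t,x))|\le\lambda^{-\delta}, \tag{3.3}$$

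$$\|b\|_\infty+\lambda^{-1}\|\nabla b\|_\infty\le\rho^C\lambda^{-\beta},\qquad\|b(t)\|_{H^4}\le\lambda^5g(t)+e^{-K}, \tag{3.4}$$

$$\operatorname{supp}b(-T)\subset\{|x|\le1\},\qquad\|b(-T)\|_{H^m}\le\kappa_m\lambda^{2m}g(-T)\quad\text{for all }m. \tag{3.5}$$

The proof occupies the rest of this section.

### 3.2 Coordinates and vector fields

Call a function $c(t,x)$ *tame* if $\|\nabla^mc\|_\infty\lesssim\rho^{C(m+1)}$ for all $m$. By (P1), $B$ and $V$ are tame. So are the Jacobian matrices of the flow maps $X$. Indeed, suppose $\Gamma=\rho^C$ bounds their Lipschitz constants and $\|\nabla^jV\|_\infty\lesssim\Gamma^j$. Then the differentiated flow equation gives $|\nabla^mX|\lesssim\Gamma^{4m-3}$ by induction.

Let $n=\xi_0\times B(0,0)/b_0$. Let $\Psi(y)$ be the point reached from $y_1\xi_0+y_2n$ by following the field $B(0,\cdot)/b_0$ for time $y_3$. The map $\Psi$ is odd, $D\Psi(0)$ is orthogonal, and $D\Psi$ is tame on a ball of radius $\rho^{-C}$. For a suitable $\ell=\rho^{-C}$, the map

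$$\widetilde\Psi(y)=D\Psi(0)y+\chi(y/\ell)\big(\Psi(y)-D\Psi(0)y\big)$$

satisfies $|D\widetilde\Psi-D\Psi(0)|\le1/2$. It is therefore a global diffeomorphism. Define $Y$ by

$$(\partial_t+V\cdot\nabla)Y=0,\qquad Y(0,\cdot)=\widetilde\Psi^{-1}.$$

Then $Y(t,\cdot)$ is an odd diffeomorphism, $(DY)^{\pm1}$ is tame, and $|\det DY|$ is comparable to $1$. Since $B\cdot\nabla Y$ is also transported,

$$\nabla Y_1(t,0)=\xi(t),\qquad B\cdot\nabla=b_0\,\partial_{Y_3}\quad\text{on }\{|Y|\le\ell\}. \tag{3.6}$$

Put

$$\mu=S\lambda^\gamma/b_0,\qquad z=(\lambda Y_1,\mu Y_2,\mu Y_3),\qquad\nu=\lambda^{-1/2}\mu^{-1}.$$

Thus $\rho^{-C}\lambda^\gamma\lesssim\mu\lesssim\rho^C\lambda^\gamma$, and $dx$ is comparable to $\nu^2dz$. Define

$$Z_1=\mu^{-1}(\mu/\lambda)^{\chi(2Y/\ell)}\partial_{Y_1},\qquad Z_2=\mu^{-1}\partial_{Y_2},\qquad Z_3=\mu^{-1}\partial_{Y_3}.$$

These fields commute with $\partial_t+V\cdot\nabla$, and $Z_i=\partial_{z_i}$ on $\{|Y|\le\ell/2\}$. The factor $(\mu/\lambda)^{\chi(2Y/\ell)}$ lies in $[\mu/\lambda,1]$, has tame logarithm, and equals $1$ for $|Y|\ge\ell$. Together with (3.6), this gives:

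**(Z)** The fields $\mu Z_i$ have tame coefficients. Their commutators, and $B\cdot\nabla$, are tame combinations of the $\mu Z_i$. Each $\lambda^{-1}\partial_{x_i}$ is a tame combination of the $Z_j$.

Let $|u|_m^2=\sum_{|I|\le m}\|Z^Iu\|^2$, where $I$ runs over words and the fields act componentwise. For tame $c$ we have $|Z^Ic|\lesssim\rho^C(\rho^C/\mu)^{|I|}\le\rho^C$. Using also Sobolev's inequality in the variable $z$, we obtain

$$|cu|_m\lesssim\rho^C|u|_m,\qquad|\nabla u|_m\lesssim\rho^C\lambda|u|_{m+1},\qquad\|u\|_\infty\lesssim\rho^C\nu^{-1}|u|_2. \tag{3.7}$$

Call $u\in C([-T,0];H^\infty)$ *regular* if there is an $N$, **independent of $m$**, such that $\sup_t|u|_m\lesssim\lambda^N$ for all $m$. By (3.7), derivatives, products and tame multiples of regular functions are regular.

If $u$ is regular and $\sup_t\|u\|_E\lesssim\lambda^N$, then $Pu$ is regular. For $P_{>1}u$ this follows from Lemma 2.2. For $P_{\le1}u$ it follows from the more general bound

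$$|P_{\le R}u|_m\lesssim\sum_{j\le m}(\rho^C/\mu)^j\|P_{\le R}u\|_{H^j}\lesssim R\|u\|_E\qquad(1\le R\le\mu^{1/2}). \tag{3.8}$$

A *weight* is a function $w(t)$ with $\lambda^{-N}\le w\le\lambda^N$ for some $N$. By (P1), $g$ is a weight.

**Lemma 3.2.** *Let $u$ be regular, $w$ a weight, and $0\le s\le1$. If $\|u\|_{H^{-s}}\lesssim w$, then $|u|_m\lesssim\rho^C\lambda^sw$ for every $m$.*

*Proof.* By (3.7), $\|u\|_{H^j}\lesssim\lambda^N(\rho^C\lambda)^j$. Interpolating between $H^{-s}$ and $H^j$, with $j$ large in terms of $N$ and $\varepsilon$, gives $\|u\|\lesssim\rho^C\lambda^sw$.

Since $|\operatorname{div}Z_i|\lesssim1$, integration by parts gives $|u|_m^2\lesssim|u|_{m-1}|u|_{m+1}$. Hence $|u|_m\lesssim\|u\|^{1-m/j}|u|_j^{m/j}$. For large $j$, this loses at most one more factor $\rho$. ∎

Note that the exponent $C$ in this lemma does not depend on $N$.

### 3.3 Bilinear and linear estimates

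Put $E_0=\lambda^{-\beta-a/2}\nu=\lambda^{-1-\beta/2}\nu$. Let $\mathcal C(w)$ be the class of even, divergence-free, regular fields $b\in C_tE$ with $\|b(t)\|_E\lesssim E_0w(t)$. Since $\|Pb\|_{H^{-\beta/2}}\le\|b\|_E$, Lemma 3.2 shows that for $b\in\mathcal C(w)$,

$$|b|_m\lesssim\rho^C\lambda^{-\beta}\nu w,\qquad|Pb|_m\lesssim\rho^C\lambda^{-1}\nu w. \tag{3.9}$$

By (3.7) it follows that

$$\lambda^\beta\|b\|_\infty+\lambda^{\beta-1}\|\nabla b\|_\infty+\lambda\|Pb\|_\infty+\|\nabla Pb\|_\infty\lesssim\rho^Cw. \tag{3.10}$$

**Lemma 3.3.** *If $b\in\mathcal C(w)$ and $b'\in\mathcal C(w')$, then $Q(b,b')\in\mathcal C(\lambda^{-3\delta}ww')$.*

*Proof.* Only the $E$ bound needs proof. For a vector field $u$, write $u^j=u\cdot\nabla Y_j$. Take $(u,s)=(b,a/2)$ or $(u,s)=(Pb,\beta/2)$. Then $\|u^1\|_{H^{-s}}\lesssim\rho^CE_0w$.

The condition $\operatorname{div}u=0$ reads $\sum_j\partial_{Y_j}(u^j/\det DY)=0$. It expresses $\partial_{Y_1}u^1$ through $u$, $\partial_{Y_2}u$ and $\partial_{Y_3}u$. Therefore

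$$\|u^1\|_{H^1}\lesssim\rho^C\mu|u|_1\lesssim\rho^C\mu\lambda^sE_0w.$$

Interpolate, using $s/(1+s)\ge\beta/3$:

$$\|u^1\|\lesssim\rho^C(\mu/\lambda)^{s/(1+s)}\lambda^sE_0w\lesssim\rho^C\lambda^{-\beta^2/3}\lambda^sE_0w .$$

Thus $u^1$ gains a factor $\lambda^{-\beta^2/3}$ over (3.9). The same holds for $b'$.

With $v=Pb$ we have $Q(b,b')=\sum_j(b'^j\partial_{Y_j}v-v^j\partial_{Y_j}b')$. Put the undifferentiated factors in $L^2$ and the others in $L^\infty$. The terms with $j=1$ have the gain just proved, and those with $j=2,3$ gain $\mu/\lambda$. Hence

$$\|Q\|\lesssim\rho^C\lambda^{-\beta-\beta^2/3}\nu ww',\qquad\|Q\|_{\dot H^{-1}}\le\|v\times b'\|\lesssim\rho^C\lambda^{-1-\beta}\nu ww'.$$

It follows that $\|Q\|_E\le\|Q\|_{\dot H^{-1}}^{a/2}\|Q\|^{\beta/2}\lesssim\rho^C\lambda^{-\beta^3/6}E_0ww'$. Finally, $\beta^3/6>3\delta$. ∎

Let $Lb=\partial_tb-Q(B,b)-Q(b,B)$ be the linearized operator.

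**Lemma 3.4.** *Let $\sigma\ge0$ be fixed. If $h\in\mathcal C(\lambda^{-\sigma}g)$, then the solution of $Lb=h$, $b(-T)=0$, belongs to $\mathcal C(\lambda^{-\sigma}g)$.*

*Proof.* With $R=\mu^{1/2}$, the equation is

$$(\partial_t+V\cdot\nabla)b=(\nabla V)b+B\cdot\nabla P_{>R}b-(\nabla B)P_{>R}b+\tilde h,$$

$$\tilde h=h+B\cdot\nabla P_{\le R}b-(\nabla B)P_{\le R}b .$$

By (2.1), the generator is skew-symmetric up to a bounded operator on each $H^m$. Friedrichs regularization therefore gives a unique $H^\infty$ solution. It is even. It is divergence-free, because $\operatorname{div}b$ is transported. It lies in $E$, because $\partial_tb-h$ is the curl of an $H^\infty$ field. Lemma 2.1 gives

$$\|b(t)\|_E\le\int_{-T}^t\frac{g(t)}{g(t')}\|h(t')\|_E\,dt'\lesssim E_0\lambda^{-\sigma}g(t).$$

It remains to show that $b$ is regular. By (3.8), $\tilde h$ is regular. Apply $Z^I$ with $|I|\le m$ to the equation.

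By (Z), $B\cdot\nabla$ is $\mu$ times a tame combination of the $Z_j$. Consider commuting a field $Z_i$ with another $Z_j$, with a tame function, or with $P_{>R}$ or one of its iterated commutators. By (Z) and Lemma 2.2, each such commutation removes one field and produces a factor $\rho^C/\mu$. Hence

$$\|[Z^I,B\cdot\nabla P_{>R}]b\|+\|Z^I((\nabla B)P_{>R}b)\|+\|[Z^I,\nabla V]b\|\lesssim\rho^CR^{-\gamma}|b|_m .$$

Use (2.1) for the main term, and note that $\rho^CR^{-\gamma}\le1$. We get

$$\frac d{dt}|b|_m\le(\|\nabla V\|_\infty+O(1))|b|_m+|\tilde h|_m .$$

The Gronwall factor is $\lesssim e^{3K}$, a power of $\lambda$ that does not depend on $m$. ∎

### 3.4 The leading term

A *profile of size $w$* is a function $F(t,z)$ such that

$$|\nabla_z^mF|\lesssim\rho^{C(j+1)}w(t)\langle z\rangle^{-j}\quad\text{for all }m,j,$$

and whose Fourier transform in $z_1$ is supported in a fixed compact subset of $\mathbb R\setminus\{0\}$. The antiderivatives $\partial_1^{-j}F$ are then profiles of size $w$ as well. Write $[F](t,x)=F(t,z(t,x))$.

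Call a function *negligible* if it is $O(\lambda^{-N})$ in $H^m$ for all $N$ and $m$. On $\{|Y|\ge\ell/2\}$ we have $|z|\ge\lambda^{\gamma/2}$, so $[F]$ is negligible there. On the complement, $Z_i=\partial_{z_i}$. Therefore $|[F]|_m\lesssim\rho^C\nu w$, and $[F]$ is regular.

**Lemma 3.5.** *Let $F$ be a profile of size $w$ and let $c$ be tame. Put $R_\pm=\lambda\rho^{\pm C_1}$, with $C_1=C_1(a)$ large.*

1. *The Fourier transform of $c[F]$ is $O(\lambda^{-N})$ on $\{|k|\le2R_-\}$, for every $N$. The part of $c[F]$ at frequencies $|k|\ge R_+$ is negligible.*
2. *Let $\mathfrak m$ be smooth away from $0$ and homogeneous of degree $d\in[-1,1]$. With $D_1=-i\partial_{z_1}$,*

$$\big\|\mathfrak m(D)(c[F])-\lambda^dc(t,0)\,[\mathfrak m(\xi D_1)F]\big\|\lesssim\lambda^{d-4\delta}\nu w .$$

*Proof.* (1) Write $[F]=\lambda^{-j}\partial_{Y_1}^j[\partial_1^{-j}F]$ and integrate by parts against $ce^{-ik\cdot x}$. Each step gains $\rho^C\langle k\rangle/\lambda\lesssim\rho^{-1}$. For the high frequencies, use $\|c[F]\|_{H^j}\lesssim\lambda^N(\rho^C\lambda)^j$.

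(2) By (1), we may replace $\mathfrak m(D)$ by $\lambda^d\tilde{\mathfrak m}(D/\lambda)$. Here $\tilde{\mathfrak m}$ is $\mathfrak m$ smoothly truncated to $\rho^{-C_1}\le|k|\le2\rho^{C_1}$. Since $\rho^{-C}\lesssim|\xi|\lesssim\rho^C$, this truncation does not change $\mathfrak m(\xi D_1)F$. The kernel $\mathcal K$ of $\tilde{\mathfrak m}$ satisfies $\int\langle y\rangle^5|\mathcal K|\lesssim\rho^C$. Suppressing $t$, we must compare

$$\int\mathcal K(y)\,c(x-y/\lambda)F(z(x-y/\lambda))\,dy\qquad\text{and}\qquad\int\mathcal K(y)\,c(0)F\big(z(x)-(\xi\cdot y,0,0)\big)\,dy .$$

Both arguments of $F$ are within $O(\rho^C|y|)$ of $z(x)$. By Taylor's formula, (3.6), and $|x|\lesssim\rho^C\mu^{-1}|z(x)|$, they differ from each other by

$$O\big(\rho^C(\lambda^{-\beta}+\lambda^{-\gamma})\langle z(x)\rangle\langle y\rangle^2\big).$$

The same bound holds for $c(x-y/\lambda)-c(0)$. By the decay of $F$ and $\nabla F$ with $j=3$, the two integrals differ by $O(\rho^C(\lambda^{-\beta}+\lambda^{-\gamma})w\langle z(x)\rangle^{-2})$. Since $\|\langle z\rangle^{-2}\|\lesssim\nu$, the claim follows. ∎

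Now take

$$F(t,z)=S'e^{-z_2^2}\iint A_\omega(t)\cos(rz_1+\omega r^\gamma z_3)\,r^{-\beta}f(\omega)\varphi(r)\,d\omega\,dr .$$

Using $(r,\omega r^\gamma)$ as integration variables, (P2) shows that $F$, $\partial_tF$ and $G$ are profiles of size $g$. They are even in $z$.

Since $F\perp\xi$, there are unique odd profiles $U_2,U_3$ with

$$F=\sum_{j=2,3}(\partial_1U_j)\ \xi\times\nabla Y_j(t,0).$$

The vectors $\xi\times\nabla Y_j(t,0)$ solve $\dot v=Mv$, because $\operatorname{tr}M=0$. So replacing $U_j$ by $\partial_tU_j$ in this formula gives $\partial_tF-MF$. Define

$$u=\lambda^{-1-\beta}\sum_{j=2,3}[U_j]\nabla Y_j,\qquad b_1=\operatorname{curl}u .$$

The field $b_1$ is even and divergence-free. Explicitly,

$$b_1=\lambda^{-\beta}\sum_{j=2,3}[\partial_1U_j]\,\nabla Y_1\times\nabla Y_j+\lambda^{-\beta}\frac\mu\lambda[\partial_2U_3-\partial_3U_2]\,\nabla Y_2\times\nabla Y_3. \tag{3.11}$$

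**Lemma 3.6.** *We have $b_1\in\mathcal C(\rho^Cg)$, $\ Lb_1\in\mathcal C(\lambda^{-2\delta}g)$, and $\|\nabla Pb_1-[G]\|_\infty\lesssim\lambda^{-2\delta}$.*

*Proof.* Write $\approx$ for equality up to $O(\lambda^{-\beta-3\delta}\nu g)$ in $L^2$. Let $u'$ be $u$ with $U_j$ replaced by $\partial_tU_j$. Since $Y$ is transported, and by Lemma 3.5(2) with $\mathfrak m=1$,

$$\partial_tb_1-\operatorname{curl}(V\times b_1)=\operatorname{curl}u'\approx\lambda^{-\beta}[\partial_tF-MF].$$

Next, $Q(b_1,B)=B\cdot\nabla Pb_1-(\nabla B)Pb_1$. By Lemma 3.5(1), $Pb_1-P_{>R_-}b_1$ is negligible. Hence $(\nabla B)Pb_1\approx0$, and Lemma 2.2 gives $B\cdot\nabla Pb_1\approx P_{>R_-}(B\cdot\nabla b_1)$.

By (3.6), for any profile $F'$ we have $B\cdot\nabla(c[F'])=S\lambda^\gamma c[\partial_3F']+(B\cdot\nabla c)[F']$, up to a negligible term. The symbol of $P$ is $\mathfrak p(k)=-i|k|^{-a}k\times{}$. So (3.11) and Lemma 3.5 give

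$$Q(b_1,B)\approx\lambda^{-\beta}S\,[\mathfrak p(\xi D_1)\partial_3F].$$

On $A_\omega\cos(rz_1+\omega r^\gamma z_3)$, the operator $\mathfrak p(\xi D_1)\partial_3$ acts as $\omega|\xi|^{-\gamma}\hat\xi\times{}$. Thus (3.1) says exactly that $Lb_1\approx0$.

We now pass to the $E$ norm. We have $b_1=\operatorname{curl}u$ and $Lb_1=\operatorname{curl}(u'-Pb_1\times B)$. The parts of $u$, $u'$ and $Pb_1\times B$ at frequencies below $R_-/2$ are negligible. For the last field this uses that $B$ is negligible above frequency $R_-/4$, by (P1). Hence the $E$ norms of $b_1$ and $Lb_1$ are $\lesssim R_-^{-a/2}$ times their $L^2$ norms, up to $O(\lambda^{-N})$ for every $N$. Both fields are regular, by the closure properties in §3.2. This proves the first two claims.

Finally, $\nabla P$ has symbol $A\mapsto|k|^{-a}(k\times A)\otimes k$. By (3.11) and Lemma 3.5(2), $\|\nabla Pb_1-[G]\|\lesssim\lambda^{-3\delta}\nu$. This difference is regular, so Lemma 3.2 and (3.7) give the $L^\infty$ bound. ∎

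### 3.5 Proof of Proposition 3.1

Put $c_0=0$ and solve

$$Lc_{j+1}=Q(b_1+c_j,b_1+c_j)-Lb_1,\qquad c_{j+1}(-T)=0 .$$

Recall that $g\le1$. By induction, Lemmas 3.3, 3.4 and 3.6 show that $c_j\in\mathcal C(\lambda^{-2\delta}g)$, and that both $L(c_{j+1}-c_j)$ and $c_{j+1}-c_j$ lie in $\mathcal C(\lambda^{-2\delta(j+1)}g)$. Therefore $B^\sharp=B+b_1+c_j$ satisfies

$$\partial_tB^\sharp-Q(B^\sharp,B^\sharp)=L(c_j-c_{j+1})=:h,\qquad\|h\|_E\lesssim\lambda^{-\delta j}.$$

We will choose a large $j$ independent of $K$.

Let $B^+$ be the solution with datum $B(-T)+b(-T)$, where

$$b(-T)=\big(1-(1-J)^j\big)\operatorname{curl}\big(\chi(4x)u(-T)\big),\qquad J=J_{\lambda^{-2}}.$$

This increment is even and divergence-free, and is supported in the unit ball for large $K$. We have $1-(1-J)^j=J\sum_{i<j}(1-J)^i$, and the curl has $L^2$ norm $\lesssim\rho^C\lambda^{-\beta}\nu g(-T)$. This proves (3.5), for all $m$ simultaneously.

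The cutoff changes $u(-T)$ by a negligible term, and $\|(1-J)^jv\|_{H^1}\lesssim\lambda^{-2j}\|v\|_{H^{j+1}}$. Hence $\tilde b=B^+-B^\sharp$ satisfies $\|\tilde b(-T)\|_E\lesssim\lambda^{-\delta j}$ for large $j$. Its equation is

$$\partial_t\tilde b=Q(B^\sharp,\tilde b)+Q(\tilde b,B^+)-h .$$

Below, $N_1$ and $N_2$ are independent of $j$, provided $K$ is large in terms of $j$. By (P1), (P3), Lemma 3.6 and (3.10), we have $\int\|\nabla PB^\sharp\|_\infty\le N_1K$. So Lemma 2.1 gives

$$\|\tilde b\|_E\lesssim e^{N_1K}\lambda^{-\delta j}$$

for as long as $B^+$ exists. Also $\|B^\sharp\|_{H^9}+\|B^+(-T)\|_{H^9}\le\lambda^{20}$. As long as $\|\tilde b\|_{H^4}\le1$, Lemma 2.3 in the standard basis then gives $\|\tilde b\|_{H^9}\le e^{N_2K}$. Choosing $j$ large, we obtain

$$\|\tilde b\|_{H^4}\le\|\tilde b\|_E^{1/2}\|\tilde b\|_{H^9}^{1/2}\le e^{-K}.$$

This holds at $t=-T$ and closes the bootstrap. So $B^+$ is smooth on all of $[-T,0]$.

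Since $b=b_1+c_j+\tilde b$, the bounds (3.3) and (3.4) follow from (3.7), (3.9), (3.10) and Lemma 3.6. ∎

## 4. One shear produces a stronger one

**Definition.** Let $B$ be an even smooth solution on $[-T,0]$, with $T\le1$. Suppose $K^5\le S\le e^{\varepsilon K}$ and $t_1:=-K/S\ge-T$. We call $B$ an *$(\varepsilon,K,S)$-shear* if the following hold, where $e=B(0,0)/|B(0,0)|$, $n$ is some unit vector orthogonal to $e$, and $\xi_0=e\times n$.

* **(S1)** $\|B(t)\|_{H^4}\le e^{\varepsilon K}$ for all $t$, and $\|B(-T)\|_{H^m}\le\kappa_me^{\varepsilon K(m+1)}$ for all $m$.
* **(S2)** $|B(t,0)|\ge1/K$ and $|M(t)B(t,0)|\le K|B(t,0)|$ for all $t$.
* **(S3)** $\int_{-T}^{t_1}\|\nabla V\|_\infty\,dt\le\varepsilon K$.
* **(S4)** On $[t_1,0]\times\mathbb R^3$ we have $|\nabla V-S\vartheta\,e\otimes n|\le\varepsilon S$, for a function $\vartheta(t,x)$ with $|\vartheta|\le1$ and $\vartheta(t,0)=1$.
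* **(S5)** On $[t_1,0]$ we have $|(\mathrm{Id}-e\otimes e)M|\le SK^{-5/4}$. On $\mathcal I=[-K^{1/10}/S,0]$ there is a scalar function $c(t)$ with $|M-(Se+c(t)\xi_0)\otimes n|\le SK^{-3/2}$.

In this section $B$ is such a shear and $K$ is large. Since $|\operatorname{Sym}(e\otimes n)|=1/2$, (S3) and (S4) give

$$e^{(1/2+\varepsilon)St}\le g(t)\le e^{(1/2-\varepsilon)St}\quad(t\ge t_1),\qquad e^{-\varepsilon K}g(t_1)\le g(t)\le g(t_1)\quad(t\le t_1). \tag{4.1}$$

**Lemma 4.1.** *Condition (P1) holds.*

*Proof.* The bounds on $\int\|\nabla V\|_\infty$ and $b_0$ are immediate.

Apply Lemma 2.3 in the basis $(e,\sqrt\varepsilon\,n,\sqrt\varepsilon\,\xi_0)$. In this basis $q\le2\sqrt\varepsilon S$ on $[t_1,0]$, and $q\le\varepsilon^{-1/2}\|\nabla V\|_\infty$ at earlier times. So $\int q\le3\sqrt\varepsilon K$. It follows that the flow maps have Lipschitz constants at most $\varepsilon^{-1/2}\rho^3$, and that $\|B\|_{H^j}\lesssim e^{3K}\rho^{C(j+1)}$ for all $j$.

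Interpolate this bound with $\|B\|\le e^{\varepsilon K}$, taking $j\ge m/\sqrt\varepsilon$. The result is $\|B\|_{H^m}\lesssim\rho^{C(m+1)}$. ∎

### 4.1 Amplification

Let $\xi$ solve (3.1). Consider the orthonormal frame

$$e(t)=\frac{B(t,0)}{|B(t,0)|},\qquad n(t)=\hat\xi(t)\times e(t),\qquad\hat\xi(t).$$

At $t=0$ it equals $(e,n,\xi_0)$. By (S2), $|\dot e(t)|\le K$. Since $\xi\perp e(t)$, (S4) and (S5) give $|\dot\xi|\le2SK^{-5/4}|\xi|$ on $[t_1,0]$. Hence on that interval

$$|e(t)-e|\le K|t|\le K^{-3},\qquad|\xi(t)-\xi_0|+|n(t)-n|\lesssim K^{-5/4}S|t|\le K^{-1/4}. \tag{4.2}$$

Put $\sigma=\sigma(\omega)=\sqrt{\omega(1-\omega)}$.

**Lemma 4.2.** *For $|\omega-1/2|\le\varepsilon$ there is a solution $A_\omega=\theta_\omega e(t)+\psi_\omega n(t)$ of (3.1) that satisfies the bound on $\partial_\omega^jA_\omega$ in (P2), and*

$$|\xi|^\beta(\theta_\omega,\psi_\omega)=e^{\sigma St}(1,\omega/\sigma)+O(K^{-7/5}e^{St/4})\quad\text{on }[t_1,0], \tag{4.3}$$

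$$\frac d{dt}\big(|\xi|^\beta\psi_\omega\big)=S\omega e^{\sigma St}+O(SK^{-7/5})\quad\text{on }[-1/S,0]. \tag{4.4}$$

*Proof.* Put $\Omega=S\omega|\xi|^{-\gamma}$. In the moving frame we have $\hat\xi\times e=n$, $\hat\xi\times n=-e$ and $n\cdot\dot e=n\cdot Me$. So (3.1) becomes

$$\frac d{dt}\begin{pmatrix}\theta\\\psi\end{pmatrix}=\begin{pmatrix}e\cdot Me& e\cdot Mn+n\cdot Me-\Omega\\ \Omega& n\cdot Mn\end{pmatrix}\begin{pmatrix}\theta\\\psi\end{pmatrix},$$

with all vectors evaluated at time $t$. Write this matrix as

$$S\left[\begin{pmatrix}0&1-\omega\\\omega&0\end{pmatrix}+\mathcal E(t)\right].$$

By (S4) and (4.2), $|\mathcal E|\le C\varepsilon$ on $[t_1,0]$.

On $\mathcal I$ the error is much smaller. There (S5) gives $c(t)=O(SK^{-5/4})$. By (4.2) the frame moves by $O(K^{-23/20})$, so $n\cdot n(t)=1+O(K^{-23/10})$. It follows that

$$e(t)\cdot Mn(t)=S+O(SK^{-3/2}),\qquad\hat\xi\cdot M\hat\xi=O(SK^{-3/2}).$$

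Since $|Me(t)|\le K$ and $\operatorname{tr}M=0$, also $n(t)\cdot Mn(t)=O(SK^{-3/2})$. Finally, $\frac d{dt}\log|\xi|=-\hat\xi\cdot M\hat\xi$ gives $|\xi|=1+O(K^{-7/5})$. Thus $\mathcal E=O(K^{-7/5})$ on $\mathcal I$.

Write $(\theta,\psi)=x_+(1,\omega/\sigma)+x_-(1,-\omega/\sigma)$. Let $\tilde A_\omega$ be the solution with $(x_+,x_-)=(1,0)$ at time $t_1$. With $\tau=St$ and $y=x_-/x_+$,

$$\Big|\frac{dy}{d\tau}+2\sigma y\Big|\le C|\mathcal E|(1+y^2),\qquad\Big|\frac{d}{d\tau}\log x_+-\sigma\Big|\le C|\mathcal E|(1+|y|).$$

So $x_+>0$ and $|y|\le C\varepsilon$ on $[t_1,0]$. On the right half of $\mathcal I$ we have $y=O(K^{-7/5})$.

Set $A_\omega=\tilde A_\omega/x_+(0)$. On the right half of $\mathcal I$, the error in (4.3) is $O(K^{-7/5}(1+|\tau|)e^{\sigma\tau})$. On the rest of $[t_1,0]$, both main terms in (4.3) are $O(e^{\tau/3})$, and $|\tau|\ge K^{1/10}/2$. This proves (4.3). The differential equation then gives (4.4).

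It remains to bound the $\omega$-derivatives. The operator $\hat\xi\times{}$ is skew. So the propagator of (3.1) from $t'$ to $t\ge t'$ has norm at most $g(t)/g(t')$. Between any two times before $t_1$, in either direction, its norm is at most $e^{\varepsilon K}$. Differentiate (3.1) in $\omega$ and apply Duhamel's formula from $t_1$. Using $S|\xi|^{-\gamma}\lesssim\rho^C$ and (4.1), we get

$$|\partial_\omega^j\tilde A_\omega(t)|\lesssim\rho^{C(j+1)}g(t)/g(t_1)\quad\text{on }[-T,0].$$

Also $x_+(0)\ge e^{(1/2-C\varepsilon)K}\ge1/(\rho g(t_1))$. The quotient rule now gives the bound in (P2). ∎

### 4.2 Choice of the superposition

**Lemma 4.3.** *For every $\eta>0$ there is $f\in C_c^\infty(1/2-\varepsilon,1/2+\varepsilon)$ such that $\int f(\omega)e^{\sigma\tau}d\omega=0$ for all $\tau$, and such that $\mathcal W(\tau)=-\int f(\omega)(\omega/\sigma)e^{\sigma\tau}d\omega$ satisfies*

$$\mathcal W(0)=1,\qquad\mathcal W'(0)=0,\qquad\sup_{[-1,0]}|\mathcal W-1|\le\eta,\qquad\int_{-\infty}^{-1}|\mathcal W|\le\eta .$$

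*Proof.* Take $f$ with $f(1-\omega)=-f(\omega)$. The first integral vanishes because $\sigma(1-\omega)=\sigma(\omega)$. Also

$$\mathcal W(\tau)=\int_{\omega<1/2}f(\omega)\frac{1-2\omega}\sigma e^{\sigma\tau}d\omega .$$

So we can obtain every function $\int\phi(\sigma)e^{\sigma\tau}d\sigma$ with $\phi\in C_c^\infty(\sigma(1/2-\varepsilon),1/2)$.

These functions are dense in the Sobolev space $W^{2,1}(-\infty,0)$. Indeed, a continuous functional that annihilates them vanishes on $e^{\sigma\tau}$ for $\sigma$ in an interval. By analyticity, it does so for all $\operatorname{Re}\sigma>0$. It is then a tempered distribution supported in $(-\infty,0]$ with zero Laplace transform, so it is zero.

A dense subspace meets a closed affine subspace of finite codimension in a dense subset. So we can approximate, within $\{\mathcal W(0)=1,\ \mathcal W'(0)=0\}$, a smooth function that equals $1$ on $[-1,0]$ and has $L^1(-\infty,-1)$ norm at most $\eta/2$. ∎

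### 4.3 The inductive step

**Proposition 4.4.** *Let $0<\varepsilon,\varepsilon^+\le\varepsilon_0$. There is $K_*(\varepsilon,\varepsilon^+)$ with the following property. If $B$ is an $(\varepsilon,K,S)$-shear with $K\ge K_*$, then there is an $(\varepsilon^+,K^+,S^+)$-shear $B^+=B+b$ on the same interval, with $K^+\ge2K$ and $S^+=K^+S$. The increment $b(-T)$ is supported in the unit ball, and*

$$\|b(-T)\|_{H^m}\le\kappa_me^{(2m\varepsilon^{1/4}-1/3)K}\qquad(m\ge0), \tag{4.5}$$

$$\|b(t)\|_{H^4}\le e^{-K/8}\qquad(t\le t_1/2), \tag{4.6}$$

$$\sup_t\|b(t)\|_{C^\alpha}\le\lambda^{\alpha-\beta+C\varepsilon^{1/4}}\qquad(0\le\alpha\le1). \tag{4.7}$$

*Proof.* Implied constants may now depend on $\varepsilon^+$. Put $\eta=\varepsilon^+/100$ and $S'=10KS/\varepsilon^+$. Take $A_\omega$ from Lemma 4.2 and $f$ from Lemma 4.3.

**Step 1: the shape of $G$.** Define

$$H(\tau,y)=\int e^{\sigma\tau}\Big(n-\frac\omega\sigma e\Big)e^{i\omega y}f(\omega)\,d\omega .$$

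By Lemma 4.3, $H(\tau,0)=\mathcal W(\tau)e$. Use the mean value theorem for $|y|\le1$, and one integration by parts for $|y|>1$. This gives, for $\tau\le0$,

$$|H(\tau,y)-\mathbf 1_{|y|\le1}\mathcal W(\tau)e|\le C_f\,e^{\tau/4}\min(|y|,|y|^{-1}).$$

Choose $\varphi\in C_c^\infty(1,\infty)$ with $\int\varphi=1$ and $0\le\varphi(r)\le\gamma\eta/(4C_fr)$. This is possible because $\int_1^\infty dr/r$ diverges. For every $z_3$,

$$C_f\int\min(|r^\gamma z_3|,|r^\gamma z_3|^{-1})\,\varphi(r)\,dr\le\eta/2 .$$

We have $\hat\xi\times A_\omega=\theta_\omega n(t)-\psi_\omega e(t)$. So (4.2) and (4.3) give, on $[t_1,0]$,

$$G=S'e^{-z_2^2}\Big(\operatorname{Re}\int e^{irz_1}H(St,r^\gamma z_3)\varphi(r)\,dr\Big)\otimes\xi_0+O(S'K^{-1/4}e^{St/4}).$$

Define $\vartheta^+(z)=e^{-z_2^2}\int_{r^\gamma|z_3|\le1}\cos(rz_1)\varphi(r)\,dr$. Then $|\vartheta^+|\le1=\vartheta^+(0)$, and for large $K$,

$$|G(t,z)-S'\vartheta^+(z)\mathcal W(St)\,e\otimes\xi_0|\le\eta S'e^{St/4}\qquad(t_1\le t\le0). \tag{4.8}$$

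For $t\le t_1$, (4.1) gives $|G|\lesssim\rho^Cg\le e^{-K/3}$. Since $S'/S\lesssim K$, condition (P3) holds.

Let $B^+$ be given by Proposition 3.1. The bounds (4.5)–(4.7) follow from (3.4), (3.5) and (4.1). Moreover,

$$\nabla V^+=\nabla V+G(t,z(t,x))+O(\lambda^{-\delta}). \tag{4.9}$$

**Step 2: the new parameters and (S5).** At the origin,

$$G(t,0)=S'\big(\mathcal W_1(t)e(t)+\mathcal W_2(t)n(t)\big)\otimes\hat\xi(t),$$

where $\mathcal W_1=-\int|\xi|^\beta\psi_\omega f\,d\omega$ and $\mathcal W_2=\int|\xi|^\beta\theta_\omega f\,d\omega$. By Lemmas 4.2 and 4.3, on $[-1/S,0]$,

$$\mathcal W_1=\mathcal W(St)+O(K^{-7/5}),\qquad\dot{\mathcal W}_1=S\mathcal W'(St)+O(SK^{-7/5}),\qquad\mathcal W_2=O(K^{-7/5}). \tag{4.10}$$

Set

$$p=S'\mathcal W_1(0)\xi_0+Sn,\qquad S^+=|p|,\qquad K^+=S^+/S .$$

Then $S^+=S'(1+o(1))$ and $\varepsilon^+K^+=(10+o(1))K$ as $K\to\infty$. In particular $(K^+)^5\le S^+\le e^{\varepsilon^+K^+}$, and $t_1^+=-1/S$.

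By (3.4) and (S2), $e^+=e+O(\lambda^{-\beta/2})$. Let $n^+$ be the normalized projection of $p$ onto $(e^+)^\perp$. Then

$$n^+=p/S^++O(\lambda^{-\beta/2})=\xi_0+O(K^{-1}),\qquad\xi_0^+=e^+\times n^+=-n+O(K^{-1}).$$

On $[t_1^+,0]$, (S5), (4.2), (4.9) and (4.10) give $(\mathrm{Id}-e^+\otimes e^+)M^+=O(S'K^{-7/5})$. Since $7/5>5/4$, the first part of (S5) holds for $B^+$.

On the new interval $\mathcal I^+$ we have $S|t|\lesssim K^{-9/10}$. There the frame moves by $O(K^{-2})$, and $M=Se\otimes n+O(S'K^{-9/4})$. Because $\mathcal W'(0)=0$, (4.10) gives $\mathcal W_1(t)=\mathcal W_1(0)+O(K^{-9/5})$. Hence

$$\begin{aligned}M^+&=e\otimes p+S'\mathcal W_2\,n\otimes\xi_0+O(S'K^{-9/5})\\&=(S^+e^+-S'\mathcal W_2\,\xi_0^+)\otimes n^++O(S'K^{-9/5}).\end{aligned}$$

Since $9/5>3/2$, the second part of (S5) holds.

**Step 3: (S1)–(S4).** Condition (S1) follows from (3.4), (3.5) and $\varepsilon^+K^+\ge9K$.

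For (S2), note that $G(t,0)B(t,0)=0$, because $\xi\perp B(t,0)$. Also $|M^+|\lesssim\rho^C$ and $|b|\le\rho^C\lambda^{-\beta}$. So at the origin $|M^+B^+|\le(K+1)|B|$ and $|B^+|=(1+o(1))|B|$. This gives (S2).

By (4.8), (4.9) and Lemma 4.3,

$$\int_{-T}^{-1/S}\|\nabla V^+\|_\infty\,dt\le3K+5\eta S'/S+o(1)\le4K\le\varepsilon^+K^+,$$

which is (S3).

Finally, on $[-1/S,0]$ we have $|\nabla V|\le2S=o(S')$. So (4.8) and (4.9) give

$$|\nabla V^+-S^+\vartheta^+(z(t,x))\,e^+\otimes n^+|\le(2\eta+o(1))S^+,$$

which is (S4). ∎

## 5. Proof of the theorem

**The first shear.** Fix $\varepsilon_1\le\varepsilon_0$ so small that $C\varepsilon_1^{1/4}\le(\beta-\alpha_0)/2$, where $C$ is the constant in (4.7). For large $K$, set $T=K^{-5}$. Let $B$ solve (1.1) on $[-T,0]$ with $B(-T)=B_*$. Uniformly in $K$, each Sobolev norm of $B$ is bounded, and $|B(t,0)|$ and $g$ are bounded below.

Let $e=B(0,0)/|B(0,0)|$. Choose a unit vector $n\perp e$ and put $\xi_0=e\times n$. We apply Proposition 3.1 with an auxiliary $\varepsilon$ satisfying $6\varepsilon^{1/4}\le\varepsilon_1$, and with

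$$S=1,\qquad S'=K^6,\qquad A_\omega(0)=-n .$$

Take any nonnegative $f$ and $\varphi$ of integral one. Then $A_\omega=-n+O(T)$ and $\xi=\xi_0+O(T)$, and the $\omega$-derivatives of $A_\omega$ are bounded. So (P1)–(P3) hold.

The resulting solution $B_1$ satisfies

$$\nabla V_1=K^6\vartheta\,e\otimes\xi_0+O(K),\qquad|\vartheta|\le1,\qquad\vartheta(t,0)=1 .$$

The direction of $B_1(0,0)$ is $e+O(\lambda^{-\beta/2})$. As the new $n$, take the normalized projection of $\xi_0$ onto $B_1(0,0)^\perp$.

For large $K$, $B_1$ is an $(\varepsilon_1,K,K^6)$-shear. Indeed, (S3) is trivial because $t_1=-T$. Conditions (S4) and (S5) follow from the last display, with $c=0$. Condition (S1) follows from (3.4), (3.5) and $\lambda^6\le e^{\varepsilon_1K}$. Condition (S2) follows as in Step 3 above.

By (3.4), $\|B_1(-T)-B_*\|_{C^{\alpha_0}}\to0$ as $K\to\infty$. Set $K_1=K$ and $S_1=K^6$.

**The iteration.** Enlarge $K_*(\varepsilon,\varepsilon^+)$ so that $K\ge K_*$ implies $\lambda\ge K$. Take $K_1\ge K_*(\varepsilon_1,\varepsilon_1)$. Given an $(\varepsilon_i,K_i,S_i)$-shear $B_i$, put $\varepsilon_{i+1}=\varepsilon_i/2$ if

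$$K_i\ge\max\{K_*(\varepsilon_i,\varepsilon_i/2),\ K_*(\varepsilon_i/2,\varepsilon_i/2)\},$$

and put $\varepsilon_{i+1}=\varepsilon_i$ otherwise. Proposition 4.4 produces $B_{i+1}$, and the condition $K_{i+1}\ge K_*(\varepsilon_{i+1},\varepsilon_{i+1})$ persists.

Since $K_i\ge2^{i-1}K_1$, the parameter is halved infinitely often, so $\varepsilon_i\to0$. The times $\tau_i=-K_i/S_i$ satisfy $\tau_{i+1}=-1/S_i$, so they increase to $0$.

**The limit.** By (4.5) and $\varepsilon_i\to0$, the data $B_i(-T)$ converge in every $H^m$. Their supports lie in a fixed compact set. So the limit $B_0$ is a divergence-free field in $C_c^\infty$. By (4.7),

$$\|B_0-B_1(-T)\|_{C^{\alpha_0}}\le\sum_iK_i^{-(\beta-\alpha_0)/2}.$$

For $K_1$ large, we therefore have $\|B_0-B_*\|_{C^{\alpha_0}}<\eta_0$ and $T<\eta_0$.

By (4.6), the $B_i$ converge in $C([-T,t];H^4)$ for every $t<0$. The limit $B$ solves (1.1) with datum $B_0$. By uniqueness and the continuation criterion of [1], it is smooth on $[-T,0)$.

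By (4.7) and $\varepsilon_i\to0$, the convergence also holds in $C([-T,0];C^\alpha)$ for every $\alpha<\beta$.

**Blow-up.** On $[\tau_i,\tau_i/2]$, (4.6) gives

$$\|B-B_i\|_{H^4}\le\sum_{l\ge i}e^{-K_l/8}\le1.$$

By (S4), $|\nabla V(t,0)|\ge S_i/2$ on this interval for large $i$. Hence

$$\int_{\tau_i}^{\tau_i/2}|\nabla V(t,0)|\,dt\ge K_i/4,\qquad|\tau_i|\,|\nabla V(\tau_i,0)|\ge K_i/2 .$$

Both lower bounds tend to infinity.

Finally, $\nabla P$ is homogeneous of degree $\beta>0$. A Littlewood–Paley decomposition gives $\|\nabla V\|_\infty\le C_\alpha\|B\|_{C^\alpha}$ for $\alpha>\beta$. So $\int\|B\|_{C^\alpha}\,dt=\infty$ for these $\alpha$. Since $H^s\subset C^1$ for $s>5/2$, the solution cannot be continued in any such space. Translating time by $T$ completes the proof. ∎
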